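\documentclass[11pt, a4paper]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Asymptotically harmonic manifolds are Einstein in rank one]{Rank one asymptotically harmonic manifolds are Einstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A complete simply connected manifold without conjugate points is
  asymptotically harmonic if its horospheres share one constant mean
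  curvature. We prove that (a) every such manifold is real analytic,
  and the second fundamental forms of its horospheres are algebraic
  functions of the normal direction; (b) in rank one, a lower bound on
  the Ricci curvature forces the metric to be Einstein; and (c) under
  the same assumptions and in even dimension $n$, the volume density in
  normal coordinates $y$ is a fixed polynomial in $|y|^2$ modulo
  multiples of $|y|^n$. No group action and no sign of the sectional
  curvature is assumed, and focal points are allowed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Ledrappier \cite{Led} was led to asymptotically harmonic metrics by a
rigidity problem for measures on the boundary of a negatively curved
manifold. Their definition is the limit, for spheres of infinite
radius, of the definition of a harmonic manifold. The central question
about them is how much of the rigid local geometry of harmonic
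manifolds survives this limit.

Let $(X,g)$ be complete, simply connected, without conjugate points and
of dimension $n \ge 2$. For $v \in SX$ we write $c_v$ for the geodesic
with initial vector $v$, and $b_v(q) = \lim_{t \to \infty}
(d(c_v(t),q) - t)$ for its Busemann function. We denote by $S_{v,r}$
the orthogonal Jacobi tensor along $c_v$ with $S_{v,r}(0) = \id$ and
$S_{v,r}(r) = 0$, and by $S_v$ its limit as $r \to \infty$. Put
$$ S(v) = S_v'(0), \qquad U(v) = -S(-v), \qquad D(v) = U(v) - S(v) \ge 0. $$

\begin{dfn}
  $X$ is {\em asymptotically harmonic} if $\tr U(v)$ is a constant $h$
  on $SX$. It has {\em rank one} if $D(v)$ is invertible for some $v
  \in SX$.
\end{dfn}

This notion of rank is due to Knieper \cite{Kn}. The known
asymptotically harmonic manifolds are the Euclidean spaces, the rank
one symmetric spaces of noncompact type and the Damek--Ricci spaces
\cite{DR}. All of them are harmonic and hence Einstein. There are no
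further examples in dimension three \cite{HKS,ScSh,KPS}, or in rank one
if there is a compact quotient \cite{FL,BFL,BCG,Zi}. Heber \cite{He}
showed that there are none among homogeneous spaces, provided that the
metric is assumed to be Einstein.

Without a group action, the existing theory is mainly concerned with
the geometry at infinity. Castillon and Sambusetti \cite{CaSam} treated
negative curvature. Knieper and Peyerimhoff \cite{KP1,KP2} worked under
the condition
\begin{equation} \label{eq:bound}
  \sup \Vert R \Vert < \infty, \qquad \sup \Vert \nabla R \Vert < \infty.
\end{equation}
They proved that rank one is equivalent to the Anosov property of the
geodesic flow, and that in rank one the visibility measures solve the
Dirichlet problem at infinity. In this article we pass from the
geometry at infinity back to the curvature tensor.

Section \ref{sec:reg} contains a regularity theorem, for which no
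assumption on the rank is needed.

\begin{theorem} \label{thm:reg}
  Let $(X,g)$ be an asymptotically harmonic manifold.
  \begin{itemize}
  \item[(a)] The metric is real analytic in harmonic coordinates.
  \item[(b)] The graph of $v \mapsto U(v)$ is a real analytic set, and
    its part over each sphere $S_pX$ is a real algebraic set. In
    particular, $U$ is analytic on an open dense subset of $SX$.
  \item[(c)] If the Ricci curvature is bounded below, then $R$ and all
    its covariant derivatives are bounded.
  \end{itemize}
\end{theorem}

Part (b) is a generic version of the smoothness theorem of Foulon and
Labourie \cite{FL}, without compactness or hyperbolicity. Its proof uses
the determinant of a Jacobi tensor. For harmonic manifolds, such a
determinant is used in \cite{Li} to study the dependence of $b_v$ on
$v$. By (c), the results of \cite{KP1,KP2} hold as soon as the Ricci
curvature is bounded below. Our main result says that it is then
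constant.

\begin{theorem} \label{thm:einstein}
  A rank one asymptotically harmonic manifold whose Ricci curvature is
  bounded below is Einstein.
\end{theorem}

The Einstein condition is the first of the infinitely many conditions of
Ledger which characterize harmonic manifolds (see \cite[Ch.~6]{Be}). Let
$\theta(p,q)$ be the volume density in polar coordinates about $p$, and
put
$$ \Theta(p,q) = \theta(p,q)/d(p,q)^{n-1}. $$
Then $X$ is harmonic if $\Theta$ depends only on the distance. In even
dimensions we obtain the following restriction on every Taylor
coefficient of $\Theta$.

\begin{theorem} \label{thm:density}
  Let $(X,g)$ be as in Theorem \ref{thm:einstein} and of even dimension
  $n$. There are constants $c_1,\dots,c_{n/2-1}$ such that, for all $p
  \in X$ and $y \in T_pX$,
  $$ \Theta(p,\exp_p y) = 1 + c_1 |y|^2 + \dots + c_{n/2-1} |y|^{n-2}
     + |y|^n f_p(y), $$
  where $f_p$ is real analytic on $T_pX$.
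\end{theorem}

Thus the Taylor polynomial of degree $n$ of the density is radial at
every point. Writing $R_v = R(\cdot,v)v$, we deduce the following.

\begin{cor} \label{cor:four}
  Let $(X,g)$ be as in Theorem \ref{thm:einstein} and of even dimension
  $n$.
  \begin{itemize}
  \item[(a)] If $n \ge 6$, then $\tr R_v^2$ is constant on $SX$.
  \item[(b)] If $n = 4$, then $X$ is half conformally flat. If it is
    also K\"ahler, it is the complex hyperbolic plane, up to scaling.
  \end{itemize}
\end{cor}

We do not prove that $f_p$ is radial. So we do not decide whether these
even-dimensional manifolds are harmonic. The remark at the end of the
paper identifies the point at which the method stops.

Sections \ref{sec:dist} and \ref{sec:had} show that the Hadamard
coefficients of $\Delta + h^2/4$, suitably normalized, converge to
constants at infinity. In Section \ref{sec:green}, Green's formula then
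identifies the imaginary part of the Hadamard parametrix, at high
frequency, with a multiple of the average of $e^{-s b_v}$ over a
visibility measure. The Taylor coefficients of this average are
polynomials in $s$, and those of positive order vanish at $s=0$. This
gives algebraic conditions on the Hadamard coefficients, which we solve
in Section \ref{sec:proof}.

The tools are classical. For the parametrix see \cite[\S 17.4]{Ho}, and
for its global use in the absence of conjugate points see \cite{Ber}.
Expressing a spectral density as a boundary term at infinity is a
standard device of scattering theory. The averages of $e^{-sb_v}$ are
the analogues of Harish-Chandra's spherical functions; on harmonic
manifolds they are studied in \cite{BKP}.

\section{Regularity} \label{sec:reg}

Let $X$ be asymptotically harmonic. Then $U$ is continuous
\cite[Lemma 3.1]{KP1}. Hence the Busemann functions are $C^2$, with
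Hessians given by the stable tensors \cite{Es}. They satisfy $|\grad
b_v| = 1$ and $\Delta b_v = h$, so they are smooth, and Bochner's
formula gives
\begin{equation} \label{eq:bochner}
  \Ric(\grad b_v, \grad b_v) = - |\Hess b_v|^2 .
\end{equation}
We also use the identity (see \cite[Lemma 2.3]{Kn})
\begin{equation} \label{eq:M}
  S(v) - S_{v,t}'(0) = M_v(t)^{-1}, \qquad
  M_v(t) = \int_0^t (S_v^* S_v)^{-1}(\tau)\, d\tau .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:reg}(a) and (c)]
  Let $e_1,\dots,e_n$ be an orthonormal basis of $T_pX$. Let $b_a$, $1
  \le a \le n(n+1)/2$, be the Busemann functions of the vectors $e_i$
  and $(e_i+e_j)/\sqrt 2$, $i<j$. Near $p$, the tensors $\grad b_a
  \otimes \grad b_a$ form a basis of the symmetric $2$-tensors. So
  \eqref{eq:bochner} can be solved for $\Ric$. In harmonic coordinates
  we obtain a system
  \begin{equation} \label{eq:system}
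    g^{kl} \partial_k \partial_l g_{ij}
      = \mathcal{F}_{ij}(g, \partial g, \partial b, \partial^2 b), \qquad
    g^{kl} \partial_k \partial_l b_a = h,
  \end{equation}
  with rational functions $\mathcal{F}_{ij}$. Differentiate the second
  equation once and regard the $\partial_m b_a$ as unknowns. The result
  is an analytic elliptic system of second order for $(g,\partial b)$,
  with principal part $g^{kl}\partial_k\partial_l$. Its smooth solutions
  are analytic \cite{Mor}. This proves (a).

  Now let $\Ric$ be bounded below. By \eqref{eq:bochner}, $\Ric$ and all
  the $\Hess b_v$ are uniformly bounded. The injectivity radius is
  infinite. By Anderson's theorem \cite{An}, each point is therefore the
  centre of a harmonic chart of uniform size in which $g$ and $g^{-1}$
  are uniformly bounded in $C^{1,\alpha}$. The bound on the Hessians
  shows that the basis $\grad b_a \otimes \grad b_a$ stays uniformly
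  nondegenerate on a ball of uniform size.

  Suppose that $g$ is uniformly bounded in $C^{k,\alpha}$ on such a
  ball, where $k \ge 1$. Schauder estimates for the second equation in
  \eqref{eq:system} bound the $b_a$ in $C^{k+2,\alpha}$ on a smaller
  ball. Hence $\mathcal{F}_{ij}$ is bounded in $C^{k-1,\alpha}$, and the
  first equation bounds $g$ in $C^{k+1,\alpha}$ on a still smaller ball.
  Part (c) follows by induction.
\end{proof}

The same estimates bound all derivatives of $b_v$ near $p$, uniformly in
$v \in S_pX$. Our next lemma shows that $S(v)$ is determined by the
geometry near the footpoint of $v$.

\begin{lemma} \label{lem:unique}
  Let $B$ be a symmetric endomorphism of $v^\perp$, and let $Y$ be the
  Jacobi tensor along $c_v$ with $Y(0) = \id$ and $Y'(0) = B$. Then
  $\det Y(t) = e^{-ht}$ near $t = 0$ if and only if $B = S(v)$.
\end{lemma}

\begin{proof}
  We have $\det S_v(t) = e^{-ht}$, since $\tr S = -h$. Conversely,
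  assume $\det Y = e^{-ht}$ near $0$. By analyticity this holds for all
  $t$. With $Q = B - S(v)$ and $M = M_v(t)$ we have $Y = S_v (\id + MQ)$.
  Hence
  $$ \det (\id + M^{1/2} Q M^{1/2}) = 1 \qquad \text{for all } t \ge 0. $$
  This symmetric matrix equals $\id$ at $t=0$ and is never singular, so
  it is positive definite. Thus $Q > -M_v(t)^{-1}$ for all $t>0$, and
  \eqref{eq:M} gives $Q \ge 0$ in the limit $t \to \infty$. The
  determinant can then equal $1$ only if $Q = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}(b)]
  By Lemma \ref{lem:unique}, the graph of $S$ is the common zero set of
  the functions
  $$ (v,B) \mapsto \partial_t^j \big( \det Y(t) - e^{-ht} \big)\big|_{t=0},
     \qquad j \ge 1. $$
  These are polynomials in $B$ and in the operators $(\nabla^i_{v,\dots,
  v} R)(\cdot,v)v$. Over a fixed point $p$ they are polynomials in
  $(v,B)$. Locally in $(p,v,B)$ they extend holomorphically to one
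  common complex neighbourhood, so finitely many of them define the zero
  set. This proves the first assertion. A continuous map whose graph is
  an analytic set is subanalytic, and therefore analytic on an open
  dense set \cite{BM}.
\end{proof}

\section{Transport along geodesic rays} \label{sec:dist}

From now on, $X$ has rank one and its Ricci curvature is bounded below.
By Theorem \ref{thm:reg}(c), condition \eqref{eq:bound} holds. We use
the following results.
\begin{itemize}
\item $\det D(v)$ is a positive constant $A$, and $D(v) \ge \rho \cdot
  \id$ for some $\rho > 0$ \cite[Thm.~1.3]{KP1}.
\item For $1 < r \le \infty$ and $0 \le t < r$ we have
  \cite[Prop.~2.5]{KP1}
  \begin{equation} \label{eq:contract}
    \Vert S_{v,r}(t) \Vert \le C e^{-\rho t/2}.
  \end{equation}
\item There is a function $a(t) \to \infty$ such that, for $v,w \in
  S_pX$ \cite[Cor.~2.3]{KP2},
  \begin{equation} \label{eq:diverge}
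    d(c_v(t),c_w(t)) \ge a(t) \angle(v,w).
  \end{equation}
\item $\theta(p,c_v(r)) = e^{hr}/\det(U(v) - S_{v,r}'(0))$ for $v \in
  S_pX$ \cite[\S 5]{KP2}.
\end{itemize}
By \eqref{eq:M} and \eqref{eq:contract}, $\Vert S(v) - S_{v,r}'(0) \Vert
\le C e^{-\rho r}$ for $r \ge 1$. Therefore
\begin{equation} \label{eq:theta}
  \theta = A^{-1} e^{hr + \psi}, \qquad |\psi| \le C e^{-\rho r}
  \quad (r \ge 1).
\end{equation}

We consider smooth functions $f(p,q)$ on the set where $r = d(p,q) \ge
1$. Derivatives act on $q$ unless stated otherwise, and $\partial_r$ is
the derivative along $Z = \grad r$. All constants are independent of $p$
and $q$.

\begin{dfn}
  The function $f$ is {\em tempered} if each $|\nabla^j f|$, $j \ge 0$,
  is bounded by a polynomial in $r$. It is {\em negligible} if for each
  $j \ge 0$ there are $C, \delta > 0$ with $|\nabla^j f| \le C
  e^{-\delta r}$.
\end{dfn}

Negligible functions form an ideal in the ring of tempered functions. We
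will use the interpolation inequality
\begin{equation} \label{eq:interpol}
  |\nabla^j f(q)| \le C_j\, \Vert f \Vert_{C^0(B)}^{1/2}\,
  \Vert f \Vert_{C^{2j}(B)}^{1/2}
\end{equation}
on the unit ball $B$ about $q$. It holds uniformly by Theorem
\ref{thm:reg}(c). It shows that a tempered function which is
$O(e^{-\delta r})$ is negligible.

\begin{lemma} \label{lem:tempered}
  The function $r$ is tempered. If $\partial_r f$ is tempered and $f$
  and all its derivatives are bounded on $\{1 \le r \le 2\}$, then $f$
  is tempered.
\end{lemma}

\begin{proof}
  Let $\eta_t$ be the flow of $Z$. For $0 \le t \le r-1$, the
  differential of $\eta_{-t}$ at $q$ preserves $Z$, and on $Z^\perp$ it
  equals $S_{-Z(q),r}(t)$. By \eqref{eq:contract} it is uniformly
  bounded. Every covariant tensor field $T$ satisfies
  \begin{equation} \label{eq:duhamel}
    T(q) = (\eta_{-t_0}^* T)(q)
      + \int_0^{t_0} (\eta_{-t}^* \mathcal{L}_Z T)(q)\, dt,
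    \qquad t_0 = d(p,q) - 1.
  \end{equation}
  So $T$ grows at most polynomially, provided that $\mathcal{L}_Z T$
  does and that $T$ is bounded on $\{r = 1\}$.

  All derivatives of $r$ are bounded on $\{r = 1\}$ by Theorem
  \ref{thm:reg}(c), and $\nabla^2 r$ is bounded on $\{r \ge 1\}$
  \cite[Lemma 2.2]{KP1}. Let $j \ge 3$ and apply $\nabla^j$ to
  $\frac12 |\nabla r|^2 = \frac12$. After a reordering of indices, the
  terms which contain $\nabla^{j+1} r$ or $\nabla^j r$ add up to
  $$ \nabla_Z \nabla^j r + \sum_{m=1}^j (\nabla^j r)(\dots,
     \underbrace{\nabla_{\textstyle\cdot}\, Z}_{m\text{-th slot}},\dots)
     = \mathcal{L}_Z \nabla^j r. $$
  The other terms, including those created by the reordering, are
  polynomials in the $\nabla^i R$ and in the $\nabla^i r$ with $i < j$.
  By induction, $r$ is tempered.

  For the second statement, note that $\mathcal{L}_Z \nabla^j f -
  \nabla^j (\partial_r f)$ is a linear combination of the $\nabla^i f$
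  with $1 \le i < j$. Its coefficients are polynomials in derivatives of
  $r$ and $R$. So we can again use \eqref{eq:duhamel} and induction.
\end{proof}

Since $\partial_r \psi = \Delta r - h$, the function $\psi$ is tempered.
In view of \eqref{eq:theta},
\begin{equation} \label{eq:psi}
  \psi \text{ and } \Delta r - h \text{ are negligible.}
\end{equation}
The next lemma is the reason why limits at infinity do not depend on the
direction.

\begin{lemma} \label{lem:const}
  Assume that $f(p,q) = f(q,p)$, that $f$ and all its derivatives are
  bounded on $\{1 \le r \le 2\}$, and that $\partial_r f$ is negligible.
  Then $f$ is the sum of a constant and a negligible function.
\end{lemma}

\begin{proof}
  Apply \eqref{eq:duhamel} to $T = df$, for which $\mathcal{L}_Z T =
  d(\partial_r f)$, and evaluate on $Z^\perp$. By \eqref{eq:contract},
  the tangential part of $df$ decays exponentially, and so does its
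  radial part $\partial_r f$. By symmetry, the gradient of $f$ in each
  of its two variables is $O(e^{-\delta r})$ for some $\delta > 0$.

  Consequently there is a function $\ell$ on $SX$ with
  $$ f(c_v(0),c_v(t)) = \ell(v) + O(e^{-\delta t}). $$
  Moreover $f(p',c_v(t)) \to \ell(v)$ for each fixed $p' \in X$. In
  particular, $\ell$ is invariant under the geodesic flow.

  Let $v \ne w$ be vectors in $S_pX$ and put $m(s) = d(c_v(s),c_w(s))$.
  Then $m(s) \to \infty$ by \eqref{eq:diverge}. For $t \ge s$,
  $$ d(c_w(s),c_v(t)) \ge \max\{ t-s,\ m(s) - (t-s) \}
     \ge \tfrac13 (m(s) + t - s). $$
  Integrating the gradient along $c_v$, we find for large $s$
  $$ | f(c_w(s),c_v(s)) - \ell(v) | \le C e^{-\delta m(s)/3}. $$
  The same holds with $v$ and $w$ interchanged, so $\ell(v) = \ell(w)$.
  Any two points lie on a common geodesic, and hence $\ell$ is constant.
  Finally, $f - \ell$ is $O(e^{-\delta r})$ and, by Lemma
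  \ref{lem:tempered}, tempered. So it is negligible.
\end{proof}

\section{Hadamard coefficients at infinity} \label{sec:had}

Let $L = \Delta + h^2/4$. The Hadamard coefficients of $L$ are the smooth
functions $u_k$ on $X \times X$ determined by $u_0 = \Theta^{-1/2}$ and
\begin{equation} \label{eq:transport}
  \Big( r \partial_r + k + \tfrac12\, r \partial_r \log \Theta \Big) u_k
  = L u_{k-1}, \qquad k \ge 1.
\end{equation}
By Theorem \ref{thm:reg}(c), they are bounded with all their derivatives
on $\{r \le 2\}$. They are symmetric:
\begin{equation} \label{eq:sym}
  u_k(p,q) = u_k(q,p).
\end{equation}
This is a theorem of Moretti \cite{Mo}. We use it in the form
\cite[Thm.~2]{Ka}, which applies whenever the geodesic segment from $p$
to $q$ contains no pair of conjugate points.

Put $a_k = r^k u_k / u_0$. Then \eqref{eq:transport} becomes
\begin{equation} \label{eq:ak}
  \partial_r a_{k+1} = r^k L u_k / u_0 .
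\end{equation}

\begin{prop} \label{prop:had}
  For each $k \ge 0$ there is a polynomial $P_k$ with constant real
  coefficients such that $a_k - P_k(1/r)$ is negligible. Moreover, for
  $r \ge 1$,
  \begin{equation} \label{eq:Luk}
    |L u_k| \le C_k\, r^{-k-2} u_0 .
  \end{equation}
\end{prop}

\begin{proof}
  We have $a_0 = 1$. Assume that the first statement holds for $k$, and
  let $\beta = \frac{n-1}{2} - k$. By \eqref{eq:theta} and
  \eqref{eq:psi},
  $$ u_k = \sqrt A\, e^{-hr/2} r^\beta \big( P_k(1/r) + f \big) $$
  with $f$ negligible. For a function $\phi$ of $r$ alone,
  $$ L (e^{-hr/2} \phi) = e^{-hr/2} \Big( \phi''
     + (\Delta r - h)\big(\phi' - \tfrac h2 \phi\big) \Big). $$
  Using \eqref{eq:psi} again, we obtain modulo negligible functions
  $$ r^k L u_k / u_0 \equiv r^{-\beta} \big( r^\beta P_k(1/r) \big)''
     = r^{-2} Q_k(1/r) $$
  with a polynomial $Q_k$. This proves \eqref{eq:Luk}. Choose a
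  polynomial $P$ with $P' = -Q_k$. By \eqref{eq:ak} and \eqref{eq:sym},
  Lemma \ref{lem:const} applies to $a_{k+1} - P(1/r)$. This gives the
  first statement for $k+1$.
\end{proof}

\section{The parametrix and the visibility measures} \label{sec:green}

Let $\omega_n$ be the volume of the unit sphere in $\R^n$. For $\lambda
\in \mathbb{C}$ we define
$$ \Phi_\lambda(p,q) = \frac{1}{\omega_n} \int_{S_pX}
   e^{-(h/2 + i\lambda)\, b_v(q)}\, dv. $$
This is an integral against the visibility measure of $p$. For real
$\lambda \ge 1$, $k \in \mathbb{Z}$ and $\gamma = \frac n2 - 1 - k$, let
$$ F_k(r) = i \pi (4\pi)^{-n/2} (2\lambda/r)^{\gamma}
   H^{(1)}_\gamma(\lambda r), $$
where $H^{(1)}_\gamma$ is the Hankel function. Then $F_0$ is the outgoing
Euclidean Green function. The recursion formula, the differential
equation and the power series of the Bessel functions give
\begin{gather}
  F_k' = -\tfrac r2 F_{k-1}, \qquad
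  F_k'' + \tfrac{n-1}{r} F_k' + \lambda^2 F_k = -k F_{k-1},
  \label{eq:Frec} \\
  \im F_k = \pi (4\pi)^{-n/2} \lambda^{n-2-2k} \sum_{j \ge 0}
  \frac{(-\lambda^2 r^2/4)^j}{j!\; \Gamma(\frac n2 - k + j)} .
  \label{eq:ImF}
\end{gather}
For $\lambda r \ge 1$ we have
\begin{equation} \label{eq:Fasym}
  F_k = \kappa(\lambda) \Big( \frac{ir}{2\lambda} \Big)^k r^{(1-n)/2}
  e^{i\lambda r} \Big( 1 + O\big( \tfrac{1}{\lambda r} \big) \Big),
\end{equation}
where $\kappa(\lambda)$ is a nonzero constant multiple of
$\lambda^{(n-3)/2}$. For $r \le 1$, the behaviour of $H^{(1)}_\gamma$ at
$0$ and \eqref{eq:Fasym} give the crude bounds
\begin{equation} \label{eq:Fnear}
  |F_k| \le C \lambda^n r^{1-n} \quad (k \ge 0), \qquad
  |F_k| \le C \lambda^{n-k} \quad (k \ge n).
\end{equation}

Fix $N \ge n$ and define the parametrix
$$ G(p,q) = \sum_{k=0}^N u_k(p,q)\, F_k(d(p,q)). $$
It is symmetric by \eqref{eq:sym}, and its imaginary part is smooth.

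\begin{prop} \label{prop:green}
  There is a real function $m_N(\lambda)$, independent of $p$, such that
  $$ | \im G(p,q) - m_N(\lambda)\, \Phi_\lambda(p,q) |
     \le C_N \lambda^{2n-N} $$
  for all $\lambda \ge 1$ and $d(p,q) \le 1$.
\end{prop}

\begin{proof}
  Write $G_p = G(p,\cdot)$. Since $\Delta r = \frac{n-1}{r} + \partial_r
  \log\Theta$, equations \eqref{eq:transport} and \eqref{eq:Frec} yield
  $$ (L + \lambda^2) G_p = -\delta_p + E_p, \qquad E_p = (L u_N) F_N. $$
  By Proposition \ref{prop:had}, \eqref{eq:theta} and \eqref{eq:Fasym},
  we have for $r \ge 1$
  $$ |G_p| \le C \lambda^n e^{-hr/2}, \qquad
     |E_p| \le C \lambda^{n-N} r^{-2} e^{-hr/2}. $$
  Together with \eqref{eq:Fnear} and $\theta \le C e^{hr}$, this gives
  for $d(p,q) \le 1$
  \begin{equation} \label{eq:error}
    \int_X \big( |G_p|\,|E_q| + |G_q|\,|E_p| \big)
    \le C \lambda^{2n-N}.
  \end{equation}

  Now fix $\lambda$ and put
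  $$ K = \sqrt A\, \kappa(\lambda) \sum_{k=0}^N P_k(0)
     \Big( \frac{i}{2\lambda} \Big)^k . $$
  This number does not depend on $p$. Proposition \ref{prop:had},
  \eqref{eq:Frec} and \eqref{eq:Fasym} show that, uniformly as $r \to
  \infty$,
  \begin{equation} \label{eq:Gasym}
  \begin{aligned}
    G_p &= e^{(i\lambda - h/2) r} \big( K + o(1) \big), \\
    \grad G_p &= (i\lambda - \tfrac h2)\, e^{(i\lambda - h/2) r}
      \big( K \grad r + o(1) \big).
  \end{aligned}
  \end{equation}

  Let $0 < d(p,q) \le 1$ and $T > 2$. Green's formula on the ball
  $B_T(p)$ and the symmetry of $G$ give
  $$ -2i \im G(p,q) + \int_{B_T(p)} \big( G_p \overline{E_q}
     - \overline{G_q} E_p \big)
     = \int_{\partial B_T(p)} \big( G_p\, \partial_r \overline{G_q}
     - \overline{G_q}\, \partial_r G_p \big). $$
  Consider the boundary point $z = c_v(T)$, $v \in S_pX$. As $T \to
  \infty$, we have $d(q,z) - T \to b_v(q)$, and this difference is
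  bounded by $1$ in absolute value. The angle at $z$ between the
  segments to $p$ and to $q$ tends to zero, by \eqref{eq:diverge}. The
  area element is $A^{-1} e^{hT} (1 + o(1))\, dv$. By \eqref{eq:Gasym}
  and dominated convergence, the boundary integral tends to
  $$ -2i\lambda\, |K|^2 A^{-1} \int_{S_pX}
     e^{-(h/2 + i\lambda) b_v(q)}\, dv. $$
  In view of \eqref{eq:error}, the proposition holds with $m_N =
  \omega_n \lambda |K|^2 / A$. The case $q = p$ follows by continuity.
\end{proof}

We now compare Taylor series in normal coordinates $y \in T_pX$, so that
$r = |y|$. Let $I$ be the ideal generated by $|y|^2$ in the ring of
formal power series. Every formal series is congruent modulo $I$ to a
unique series $\sum_l H_l$, where $H_l$ is a homogeneous polynomial of
degree $l$ which is harmonic for the Euclidean Laplacian. We write
$\pi_l f = H_l$ for the $l$-th term obtained from the Taylor series of
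$f$.

Call $k \ge 0$ {\em admissible} if $\frac n2 - k$ is not a pole of
$\Gamma$. For even $n$ this means $k < n/2$. For odd $n$ it is no
restriction.

\begin{prop} \label{prop:null}
  Let $k$ be admissible. Then $u_k(p,p)$ does not depend on $p$, and the
  Taylor series of $u_k(p,\exp_p y) - u_k(p,p)$ lies in $I$.
\end{prop}

\begin{proof}
  In \eqref{eq:ImF}, the terms with $j \ge 1$ belong to $I$. Hence
  \begin{equation} \label{eq:pil}
    \pi_l (\im G_p) = \pi (4\pi)^{-n/2} \lambda^{n-2} \sum_{k=0}^N
    \frac{\pi_l u_k}{\Gamma(\frac n2 - k)}\, \lambda^{-2k}.
  \end{equation}
  For $l = 0$, Proposition \ref{prop:green} says that this expression
  equals $m_N(\lambda) + O(\lambda^{2n-N})$. As $N$ is arbitrary and
  $m_N$ does not depend on $p$, the first statement follows. We also see
  that, for large $N$, the quotient $m_N(\lambda)/\lambda^{n-2}$ has a
  positive limit as $\lambda \to \infty$.

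  Let $l \ge 1$. On the unit ball of $T_pX$ consider the function
  $$ x \mapsto \big( \im G_p - m_N \Phi_\lambda(p,\cdot) \big)
     (\exp_p (x/\lambda)). $$
  It is $O(\lambda^{2n-N})$. Each of its derivatives is $O(\lambda^n)$,
  by \eqref{eq:ImF} and the uniform bounds on the derivatives of the
  $b_v$. The Euclidean version of \eqref{eq:interpol} therefore gives
  \begin{equation} \label{eq:compare}
    \pi_l (\im G_p) - m_N(\lambda)\, \pi_l \Phi_\lambda(p,\cdot)
    = O(\lambda^{l + 2n - N/2}).
  \end{equation}
  For large $N$, \eqref{eq:pil} and \eqref{eq:compare} show that $\pi_l
  \Phi_\lambda(p,\cdot)$ remains bounded as $\lambda \to \infty$.

  On the other hand, $\pi_l \Phi_\lambda(p,\cdot)$ is a polynomial in
  $\lambda$, because $b_v(p) = 0$. So it is constant. For $\lambda =
  ih/2$ we have $\Phi_\lambda \equiv 1$, and hence this constant is zero.

  Thus \eqref{eq:pil} is $O(\lambda^{l + 2n - N/2})$ for every large
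  $N$. It follows that $\pi_l u_k = 0$ for all admissible $k$.
\end{proof}

\section{The Einstein condition and the volume density} \label{sec:proof}

It remains to translate Proposition \ref{prop:null} into a statement
about $\Theta$. Throughout this section we identify functions with their
Taylor series at $p$.

\begin{prop} \label{prop:radial}
  Let $k$ be admissible. There are constants $c_1,\dots,c_k$, independent
  of $p$, such that
  $$ \Theta \equiv 1 + c_1 r^2 + \dots + c_k r^{2k} \pmod{I^{k+1}}. $$
\end{prop}

\begin{proof}
  For $k = 0$ this is Proposition \ref{prop:null}, since $\Theta =
  u_0^{-2}$. In particular, $r\partial_r \log\Theta \in I$. For $j \ge 1$
  and every series $f$,
  $$ \Delta(r^{2j} f) = 2j\, r^{2j-2} \big( 2j + n - 2 + 2 r\partial_r
     + r\partial_r \log\Theta \big) f + r^{2j} \Delta f. $$
  So $L$ maps $I^{j}$ into $I^{j-1}$. For a homogeneous polynomial $H_l$
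  of degree $l$ we get
  \begin{equation} \label{eq:Lgraded}
    L(r^{2j} H_l) \equiv 2j\, (2j + n - 2 + 2l)\, r^{2j-2} H_l
    \pmod{I^j}.
  \end{equation}

  Let $k \ge 1$ be admissible, and assume the proposition for $k-1$.
  Then
  $$ \Theta \equiv \Theta^0 + r^{2k} \sum_{l \ge 0} H_l \pmod{I^{k+1}},
     \qquad \Theta^0 = 1 + c_1 r^2 + \dots + c_{k-1} r^{2k-2}, $$
  with harmonic homogeneous polynomials $H_l$. Let $u_i^0 \in \R[[r^2]]$
  be the solutions of the transport equations with $\Theta$ replaced by
  $\Theta^0$, and with $L$ replaced by
  $$ L^0 = \partial_r^2 + \Big( \frac{n-1}{r} + \partial_r \log\Theta^0
     \Big) \partial_r + \frac{h^2}{4}. $$
  These series do not depend on $p$. We claim that, for $0 \le i \le k$,
  \begin{equation} \label{eq:claim}
    w_i := u_i - u_i^0 \equiv r^{2(k-i)} \sum_{l \ge 0} \alpha_{i,l} H_l
    \pmod{I^{k-i+1}},
  \end{equation}
  where the $\alpha_{i,l}$ are nonzero and depend only on $n,k,i,l$.

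  For $i = 0$ this holds with $\alpha_{0,l} = -\frac12$. Let $i \ge 1$
  and $j = k - i + 1$, so that $1 \le j \le k$. The series $r\partial_r
  \log(\Theta/\Theta^0)$ lies in $I^k \subset I^j$. So does
  $$ (L - L^0) u_{i-1}^0 = \big( r\partial_r \log(\Theta/\Theta^0) \big)
     \cdot r^{-1} \partial_r u_{i-1}^0 . $$
  Subtracting the two transport equations, we obtain
  $$ \Big( r\partial_r + i + \tfrac12\, r\partial_r \log\Theta \Big) w_i
     \equiv L w_{i-1} \pmod{I^j}. $$
  The operator on the left preserves every power of $I$. On each quotient
  $I^a/I^{a+1}$ it acts as $r\partial_r + i$, which is invertible. By
  \eqref{eq:Lgraded}, the claim holds for $i$ with
  $$ \alpha_{i,l} = \frac{2j\,(2j + n - 2 + 2l)}{2j - 2 + l + i}\;
     \alpha_{i-1,l} \ne 0. $$

  For $i = k$, \eqref{eq:claim} reads
  $$ u_k \equiv u_k^0(0) + \sum_{l \ge 0} \alpha_{k,l} H_l \pmod I. $$
  By Proposition \ref{prop:null}, $H_l = 0$ for $l \ge 1$, and $c_k :=
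  H_0$ does not depend on $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:einstein}]
  If $n = 2$, then \eqref{eq:bochner} gives $\Ric = -h^2 g$. If $n \ge
  3$, then $k = 1$ is admissible. Since
  $$ \Theta(p,\exp_p y) = 1 - \tfrac16 \Ric(y,y) + O(|y|^3), $$
  Proposition \ref{prop:radial} yields $\Ric = -6 c_1 g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
  Apply Proposition \ref{prop:radial} with $k = n/2 - 1$. The function
  $$ \Theta(p,\exp_p y) - 1 - c_1 |y|^2 - \dots - c_{n/2-1} |y|^{n-2} $$
  is analytic by Theorem \ref{thm:reg}(a), and its Taylor series at $0$
  is divisible by $|y|^n$. By the Weierstrass division theorem, the
  quotient converges near $0$. Away from $0$ it is clearly analytic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
  On an Einstein manifold, the coefficient of $r^4$ in
  $\Theta(p,c_v(r))$ equals $\frac{1}{72} \Ric(v,v)^2 - \frac{1}{180}
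  \tr R_v^2$. For $n \ge 6$ it equals $c_2$, which proves (a).

  For $n = 4$ it equals $f_p(0)$, so $\tr R_v^2$ is constant on each
  sphere $S_pX$. A unit vector $v$ identifies $v^\perp$ with each of the
  spaces $\Lambda^\pm_p$ of self-dual and anti-self-dual $2$-forms. Under
  these identifications, the traceless part of $R_v$ is $\frac12 (W^+ +
  W^-)$. As $v$ varies, the resulting isometry $\sigma: \Lambda^-_p \to
  \Lambda^+_p$ runs through a full orbit of $SO(3)$. Hence $\langle W^+,
  \sigma W^- \sigma^{-1} \rangle$ is constant on this orbit, and the
  constant is zero because $W^\pm$ are traceless. The traceless symmetric
  endomorphisms of $\R^3$ form an irreducible representation of $SO(3)$,
  so $W^+(p) = 0$ or $W^-(p) = 0$. By analyticity, one of the two tensors
  vanishes identically.

  We have $2h = \tr D > 0$, so the scalar curvature is negative by
  \eqref{eq:bochner}. In the K\"ahler case this implies $W^+ \ne 0$ for
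  the complex orientation. Therefore $W^- = 0$. A K\"ahler--Einstein
  surface with $W^- = 0$ has constant holomorphic sectional curvature.
\end{proof}

\begin{rmk}
  The parity of $n$ enters only through the factor $1/\Gamma(\frac n2 -
  k)$ in \eqref{eq:pil}. For odd $n$ it never vanishes. In that case
  Proposition \ref{prop:radial} holds for all $k$, and analyticity shows
  that $X$ is harmonic. For even $n$ it vanishes for $k \ge n/2$, and
  the comparison in Section \ref{sec:green} gives no information on
  $\pi_l u_k$ for these $k$. This is why the function $f_p$ in Theorem
  \ref{thm:density} is left undetermined.
\end{rmk}

\end{document}
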